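\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{para}[equation]{}

\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\val}[1]{\llbracket #1 \rrbracket}
\newcommand{\rel}[1]{\mathrel{#1}}

\title{Permutable Representations for Congruence Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
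\maketitle

\begin{abstract}
We represent the congruences of an algebra by matrices with entries in a locale, in such a way that joins become matrix products. We deduce that the congruence lattice of any algebra in a congruence modular variety embeds into the congruence lattice of an algebra with a Mal'cev operation. In particular it is a lattice of permuting equivalence relations, which strengthens the theorem of Freese and J\'onsson that it is Arguesian. We also show that every modular congruence variety is the congruence variety of a congruence permutable variety, and that there is a largest modular congruence variety.

For finite algebras the embedding comes from restriction to minimal sets. In an infinite algebra these need not exist, and we work instead over a Boolean locale of polynomial maps, returning to sets by a change of base.
\end{abstract}

\noindent\textbf{Introduction}

\vspace{1ex}

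\noindent{\bf Permutable context.}
Mal'cev \cite{Ma} showed that the congruences of all the algebras in a variety permute if and only if the variety has a term $m$ with
$$m(x,y,y)\approx x\approx m(y,y,x).$$
The join of two congruences is then their composite as relations. A lattice is called \emph{linear}, or of \emph{type 1}, if it is isomorphic to a lattice of pairwise permuting equivalence relations. J\'onsson \cite{J1} proved that linear lattices satisfy the Arguesian identity, which is stronger than the modular law. Haiman \cite{H1,H2} found an infinite sequence of higher Arguesian identities valid in linear lattices, and constructed Arguesian lattices which are not linear.

\vspace{1ex}

\noindent{\bf Modular context.}
A variety is \emph{congruence modular} if the congruence lattices of its members are modular. Permutable varieties have this property, and so do many others, for instance the variety of lattices. The \emph{congruence variety} of a variety $\V$ is the variety of lattices generated by the congruence lattices of the members of $\V$; see the survey \cite{J2}. Freese and J\'onsson \cite{FJ} proved the following: \emph{every modular congruence variety is Arguesian.}

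Further identities valid in all modular congruence varieties were found by Freese, Herrmann and Huhn \cite{FHH}, and Freese \cite{Fr} showed that Haiman's non-linear lattices belong to no modular congruence variety. Lipparini \cite{Li}, and Freese and Lipparini \cite{FL}, extended results of this kind to algebras with a difference term and to varieties with a weak difference term. These theorems establish particular identities, or exclude particular lattices.

\vspace{1ex}

\noindent{\bf\emph{Finite modular context.}}
For a finite algebra $A$ in a congruence modular variety, the tame congruence theory of Hobby and McKenzie \cite[Chapter 8]{HM} gives an actual representation. Congruences are restricted to the minimal sets, which are minimal images of suitable unary polynomials, and on these sets they permute. Thus: \emph{the congruence lattice of $A$ embeds into that of an algebra with a Mal'cev operation.} This is the closest earlier result. It depends on finiteness both for the existence of the minimal sets and for their structure.

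\vspace{1ex}

\noindent{\bf\emph{General modular context.}}
Without finiteness there remains the problem of whether congruence lattices can tell modularity from permutability. It comprises three questions, which to our knowledge have been open.
\begin{itemize}
\item[(a)] Is the congruence lattice of every algebra in a congruence modular variety linear?
\item[(b)] Is every modular congruence variety the congruence variety of a permutable variety?
\item[(c)] Is there a largest modular congruence variety?
\end{itemize}
We answer all three in the affirmative.

\vspace{1ex}

\noindent{\bf Relations with values in a locale.}
Such relations also appear in the Tannakian reading of Galois theory given by Dubuc and Szyld \cite{DS}, which builds on Joyal and Tierney \cite{JT}. There a locale is a commutative algebra of sup-lattices, and relations are matrices over that algebra. A representation is allowed to be \emph{non-neutral}, that is, to take values in relations over a locale instead of relations between sets. Its properties are verified by matrix calculations and then interpreted by a change of base.

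Our construction for congruence lattices has a similar form. A type 1 representation is a neutral representation in which joins go to products. We construct a non-neutral one, over a locale which records all the ways of shrinking $A$ by polynomials while keeping a given pair of elements apart. This locale does the work of a minimal set. What we take from \cite{DS} is the terminology and the calculus of relations; its theorems on comodules are not needed.

Some other ideas have known sources. The use of unary polynomials is that of \cite{HM}. The equations in proposition \ref{approx} are those of the approximate Mal'cev operations of Bourn and Janelidze \cite{BJ}. They are obtained one pair at a time, as in the local-to-global arguments of Freese and Valeriote \cite{FV} and Horowitz \cite{Ho}. The passage from a tree to a Boolean algebra is the usual one in forcing.

\vspace{1ex}

\noindent{\bf The content of the paper.}

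\vspace{1ex}

\noindent\emph{Notation.} We work in ordinary set theory with choice. Algebras are non-empty and their operations are finitary. A \emph{polynomial} of $A$ is a term operation in which some variables may be replaced by elements of $A$. We write $a\rel{\varphi}b$ for $(a,b)\in\varphi$, and use the same notation coordinatewise for tuples. The congruence lattice of $A$ is $\Con A$, with bounds $0$ and $1$.

\vspace{1ex}

\noindent\emph{Section \ref{sec:prelim}.} We define representations of a lattice over a locale and establish the change of base. We state the results of universal algebra that are used later, and associate to a variety $\V$ a permutable variety $\V^\flat$.

\vspace{1ex}

\noindent\emph{Section \ref{sec:poly}.} We fix a completely meet irreducible congruence $\theta$ and study the polynomials which keep a pair apart modulo $\theta$. When the cover of $\theta$ is abelian, they provide approximate Mal'cev operations on finite sets.

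\vspace{1ex}

\noindent\emph{Section \ref{sec:locale}.} We construct the locale and the representation of $\Con A$ over it.

\vspace{1ex}

\noindent\emph{Section \ref{sec:main}.} We prove that $\Con A$ embeds into $\Con B$ for some $B\in\V^\flat$, and deduce the answers to (a), (b) and (c), together with a compactness theorem for congruence identities.

\vspace{1ex}

\noindent\emph{Appendix \ref{sec:local}.} We show that operations given separately on each finite subset of a structure can be made global in an elementary extension, provided that one of them is a Mal'cev operation.

\section{Preliminaries on $\ell$-relations and congruences}\label{sec:prelim}

\begin{para}{\bf Matrices over a locale.}
Let $\Lambda$ be a locale, regarded as a complete lattice in which finite meets distribute over joins, and let $X$ be a set. In the terminology of \cite[section 1]{DS}, an \emph{$\ell$-relation} on $X$ is a map $E\colon X\times X\to\Lambda$. It is the matrix of an endomorphism of the free $\Lambda$-module $\Lambda^X$ in sup-lattices, and it is also a relation on the constant sheaf $X$ over $\Lambda$ \cite[section 2]{DS}. The product and the meet of two $\ell$-relations are
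$$(E\cdot F)(x,y)=\bigvee_{z\in X}E(x,z)\wedge F(z,y),\qquad (E\wedge F)(x,y)=E(x,y)\wedge F(x,y).$$
\end{para}

\begin{definition}\label{rep}
A \emph{representation} of a bounded lattice $L$ over $\Lambda$ consists of a non-empty set $X$ and of $\ell$-relations $E_\varphi$ on $X$, for $\varphi\in L$, such that:

\vspace{1ex}
\noindent R1) $E_\varphi(x,x)=1$, $\;E_\varphi(x,y)=E_\varphi(y,x)$, and $E_1(x,y)=1$.

\noindent R2) $E_{\varphi\wedge\psi}=E_\varphi\wedge E_\psi$.

\noindent R3) $E_{\varphi\vee\psi}=E_\varphi\cdot E_\psi$.
\vspace{1ex}

\noindent It is \emph{neutral} if $\Lambda=\{0,1\}$ and $E_0$ is the equality of $X$.
\end{definition}

By R3), each $E_\varphi$ is transitive and any two of them commute. Hence a neutral representation is a homomorphism of bounded lattices from $L$ onto a lattice of permuting equivalence relations.

\begin{para}\label{values}{\bf Change of base.}
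Let $\mathcal{L}$ be the first order language with a binary symbol $R_\varphi$ for each $\varphi\in L$. Suppose given a representation over a complete Boolean algebra $\Lambda$. Each formula with parameters in $X$ has a value in $\Lambda$. We put
$$\val{R_\varphi(x,y)}=E_\varphi(x,y),\qquad \val{x=y}=E_0(x,y),$$
and interpret the connectives by the Boolean operations and the quantifiers by joins and meets over $X$.
\end{para}

\begin{proposition}\label{base}
In the situation of \ref{values}, assume $0\neq1$ in $\Lambda$. Then there is an ordinary $\mathcal{L}$-structure $Y$ which satisfies every sentence of value $1$. In $Y$, and in each of its elementary extensions, the relations $R_\varphi$ form a neutral representation of $L$.
\end{proposition}

\begin{proof}
The $\ell$-relation $E_0$ is reflexive, symmetric and transitive, and $E_0\cdot E_\varphi=E_\varphi=E_\varphi\cdot E_0$. So the axioms of equality have value $1$. Classical first order logic is sound for values in a complete Boolean algebra \cite{RS}, hence the sentences of value $1$ form a consistent theory. Let $Y$ be a model of it. Conditions R1)--R3) say that certain sentences have value $1$; for R3) the sentence is
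$$\forall x\,\forall y\;\big(R_{\varphi\vee\psi}(x,y)\leftrightarrow\exists z\,(R_\varphi(x,z)\wedge R_\psi(z,y))\big).$$
The sentence $\forall x\,\forall y\,(R_0(x,y)\leftrightarrow x=y)$ has value $1$ as well. These sentences define neutral representations.
\end{proof}

\begin{para}\label{centralizer}{\bf Centralizers.}
Let $\beta,\delta$ be congruences of an algebra $A$. The \emph{centralizer} $(\delta:\beta)$ is the set of pairs $(a,b)$ such that, for every polynomial $r(x,\bar y)$ and all tuples $\bar u\rel{\beta}\bar v$,
$$r(a,\bar u)\rel{\delta}r(a,\bar v)\iff r(b,\bar u)\rel{\delta}r(b,\bar v).$$
It is an equivalence relation which contains $\delta$ and is preserved by unary polynomials, so it is a congruence. The inequality $\alpha\leq(\delta:\beta)$ is the term condition $C(\alpha,\beta;\delta)$ of \cite{FM}. (That condition allows a tuple in place of $x$, but its coordinates can be changed one at a time.) The \emph{commutator} $[\alpha,\beta]$ is the least $\delta$ for which it holds.
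\end{para}

\begin{para}\label{facts}{\bf Congruence modular varieties.}
We use three facts about a congruence modular variety $\V$.
\begin{enumerate}
\item (Day \cite{Da}.) There are terms $e_0,\dots,e_n$ such that $\V$ satisfies
\begin{gather*}
e_0(x,y,z,u)\approx x,\qquad e_n(x,y,z,u)\approx u,\qquad e_i(x,y,y,x)\approx x\ \text{ for all } i,\\
e_i(x,x,y,y)\approx e_{i+1}(x,x,y,y)\ \text{ for even } i<n,\\
e_i(x,y,y,z)\approx e_{i+1}(x,y,y,z)\ \text{ for odd } i<n.
\end{gather*}
\item (\cite[Proposition 4.2]{FM}.) For congruences of an algebra in $\V$, we have $\alpha\leq(\delta:\beta)$ if and only if $\beta\leq(\delta:\alpha)$.
\item (Herrmann and Gumm, see \cite[Theorem 5.5]{FM}.) There is a \emph{difference term} $d$. This means that $\V$ satisfies $d(x,x,y)\approx y$, and that $d(a,b,b)\rel{[\alpha,\alpha]}a$ whenever $\alpha$ is a congruence of an algebra in $\V$ and $a\rel{\alpha}b$.
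\end{enumerate}
\end{para}

\begin{para}\label{flat}{\bf The variety $\V^\flat$.}
An identity is \emph{linear} if it has the form $f(\bar x)\approx g(\bar y)$ or $f(\bar x)\approx y$, where $f,g$ are operation symbols applied directly to variables, possibly repeated. A term $f$ of positive arity is \emph{idempotent} in $\V$ if $\V$ satisfies $f(x,\dots,x)\approx x$. Idempotent terms map every congruence class into itself.

Take an operation symbol for each idempotent term of $\V$, and one further ternary symbol $m$. Let $\Sigma_\V$ consist of the linear identities between the former symbols which hold in $\V$, together with the Mal'cev identities for $m$. We denote by $\V^\flat$ the variety defined by $\Sigma_\V$. It is congruence permutable.

The underlying set of any $A\in\V$ carries an algebra of $\V^\flat$. Indeed, keep the idempotent term operations, and let $m(x,y,z)$ be $z$ if $x=y$ and $x$ otherwise.
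\end{para}

\begin{para}\label{PW}{\bf Congruence identities.}
We say that $\V$ \emph{satisfies} an inequality $P\leq Q$ between lattice terms if it holds in $\Con A$ for every $A\in\V$. For $n\geq2$, let $P_n$ be the expression obtained from $P$ by reading meets as intersections, and each join $\alpha\vee\beta$ as the composite $\alpha\circ\beta\circ\alpha\circ\cdots$ with $n$ factors. On congruences in a permutable variety, $P_n$ and $P$ take the same value.

Pixley \cite{Pi} and Wille \cite{Wi} construct effectively a finite set $U_n(P,Q)$ of linear identities, which imply that all their operation symbols are idempotent, with the following properties.
\begin{enumerate}
\item $\V$ has terms satisfying $U_n(P,Q)$ if and only if the inclusion $P_2\subseteq Q_n$ holds for all congruences of all algebras in $\V$.
\item If $\V$ satisfies $P\leq Q$, then it has terms satisfying $U_n(P,Q)$ for some $n$.
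\end{enumerate}
In particular, a permutable variety satisfies $P\leq Q$ if and only if it has terms satisfying $U_2(P,Q)$.
\end{para}

\section{Polynomials at a critical pair}\label{sec:poly}

\begin{para}\label{setting}
In this section and the next, $A$ is an algebra in a congruence modular variety $\V$, and $\theta$ is a completely meet irreducible congruence of $A$. That is, there is a least congruence $\theta^*$ strictly above $\theta$. We put
$$\gamma=(\theta:\theta^*).$$
A pair $(s,t)$ is \emph{critical} if it belongs to $\theta^*$ but not to $\theta$. A unary polynomial $p$ is \emph{admissible} at a critical pair $(s,t)$ if $(p(s),p(t))\notin\theta$. In that case $(p(s),p(t))$ is again critical.
\end{para}

We begin with the congruences which are not below $\gamma$. An admissible polynomial can always move the whole algebra into one of their classes.

\begin{lemma}\label{collapse}
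Let $(s,t)$ be critical and let $\varphi\not\leq\gamma$. There is a polynomial $p$, admissible at $(s,t)$, such that $p(A)$ is contained in a single $\varphi$-class.
\end{lemma}

\begin{proof}
By \ref{facts}, item 2, we have $\theta^*\not\leq(\theta:\varphi)$. Since $(\theta:\varphi)$ contains $\theta$, it equals $\theta$, and so it does not contain $(s,t)$. The statement is symmetric in $s$ and $t$. We may therefore assume that there are a polynomial $r$ and tuples $\bar u\rel{\varphi}\bar v$ such that the elements
$$a=r(t,\bar u),\qquad b=r(s,\bar u),\qquad b'=r(s,\bar v),\qquad a'=r(t,\bar v)$$
satisfy $(b,b')\in\theta$ and $(a,a')\notin\theta$. Using the Day terms, define
$$p_i(z)=e_i\big(a,\;r(z,\bar u),\;r(z,\bar v),\;a'\big).$$
For all $z$ we have $p_i(z)\rel{\varphi}e_i(a,r(z,\bar u),r(z,\bar u),a)=a$. So the image of each $p_i$ lies in one $\varphi$-class.

It remains to see that some $p_i$ is admissible. We have $p_i(t)=e_i(a,a,a',a')$ and $p_i(s)=e_i(a,b,b',a')$. For even $i$, $p_i(t)=p_{i+1}(t)$. For odd $i$,
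$$p_i(s)\rel{\theta}e_i(a,b,b,a')=e_{i+1}(a,b,b,a')\rel{\theta}p_{i+1}(s).$$
If $p_i(s)\rel{\theta}p_i(t)$ for every $i$, it follows that $a=p_0(t)\rel{\theta}p_n(t)=a'$, a contradiction.
\end{proof}

The case of a non-abelian cover is standard, and it follows at once from the lemma.

\begin{proposition}\label{nonabelian}
Assume $\theta^*\not\leq\gamma$. The map $\Con A\to\{0,1\}$ which sends $\varphi$ to $0$ if and only if $\varphi\leq\theta$ is a homomorphism of bounded lattices.
\end{proposition}

\begin{proof}
The map clearly preserves joins and bounds. For meets, let $\varphi,\psi\not\leq\theta$. The hypothesis gives $\gamma=\theta$, so lemma \ref{collapse} applies to both congruences. Apply it to $\varphi$ and any critical pair, obtaining a critical pair in $\varphi$. Apply it to $\psi$ and this new pair, obtaining a critical pair in $\varphi\wedge\psi$. Thus $\varphi\wedge\psi\not\leq\theta$.
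\end{proof}

\begin{assumption}\label{abelian}
From here to the end of section \ref{sec:locale} we assume $\theta^*\leq\gamma$.
\end{assumption}

Thus $[\theta^*,\theta^*]\leq\theta$, and the two members of a critical pair lie in the same $\gamma$-class.

\begin{lemma}\label{qc}
Let $(s,t)$ be critical and let $K$ be its $\gamma$-class. For each $c\in K$, the polynomial $q_c(z)=d(z,c,c)$ is admissible at $(s,t)$, maps $K$ into $K$, and fixes $c$.
\end{lemma}

\begin{proof}
The last two claims hold because $d$ is idempotent. Suppose $d(s,c,c)\rel{\theta}d(t,c,c)$. Since $(c,s)\in(\theta:\theta^*)$ and $(s,t)\in\theta^*$, we may replace $c$ by $s$, and we obtain
$$s=d(s,s,s)\rel{\theta}d(t,s,s).$$
But $d(t,s,s)\rel{\theta}t$, by \ref{facts}, item 3, and $[\theta^*,\theta^*]\leq\theta$. This contradicts $(s,t)\notin\theta$.
\end{proof}

The difference term satisfies one of the two Mal'cev identities. The polynomials $q_c$ allow us to obtain the other on any finite set.

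\begin{proposition}\label{approx}
Let $(s,t)$ be critical, let $K$ be its $\gamma$-class, and let $F\subseteq K$ be finite. There are a unary polynomial $p$, admissible at $(s,t)$, and a ternary polynomial $\mu$, such that $p(K)\subseteq K$, $\mu(K^3)\subseteq K$, and
$$\mu(x,y,y)=p(x)=\mu(y,y,x)\qquad\text{for all }x,y\in F.$$
\end{proposition}

\begin{proof}
By induction on the finite set $S\subseteq K\times K$, we construct $p$ admissible at $(s,t)$ and $\mu$, both preserving $K$, such that
$$\text{(i)}\ \ \mu(y,y,z)=p(z)\ \text{ for all }y,z\in A,\qquad\quad\text{(ii)}\ \ \mu(x,y,y)=p(x)\ \text{ for }(x,y)\in S.$$
The case $S=F\times F$ is the proposition. For $S=\emptyset$ take $p(z)=z$ and $\mu(x,y,z)=z$.

Suppose that $p,\mu$ work for $S$, and let $(a,b)\in K\times K$. Put $c=\mu(a,b,b)\in K$, and define
$$p'(z)=q_c(p(z)),\qquad \mu'(x,y,z)=d\big(p(x),\;\mu(x,y,y),\;q_c(\mu(x,y,z))\big).$$
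Both preserve $K$. The pair $(p(s),p(t))$ is critical and lies in $K$, so $p'$ is admissible at $(s,t)$ by lemma \ref{qc}. For (i) we compute
$$\mu'(y,y,z)=d\big(p(y),p(y),q_c(p(z))\big)=p'(z).$$
For $(x,y)\in S$ we have
$$\mu'(x,y,y)=d\big(p(x),p(x),q_c(p(x))\big)=p'(x).$$
Finally, for the new pair,
$$\mu'(a,b,b)=d\big(p(a),c,q_c(c)\big)=d\big(p(a),c,c\big)=p'(a).$$
So $p',\mu'$ work for $S\cup\{(a,b)\}$.
\end{proof}

\begin{proposition}\label{join}
Let $(s,t)$ be critical, let $K$ be its $\gamma$-class, and let $a,b\in K$ and $\varphi,\psi\in\Con A$ satisfy $(a,b)\in\varphi\vee\psi$. There are a polynomial $p$, admissible at $(s,t)$, and an element $c$ in the $\gamma$-class of $p(s)$, such that
$$p(a)\rel{\varphi}c\rel{\psi}p(b).$$
\end{proposition}

\begin{proof}
If $\varphi\not\leq\gamma$, take $p$ from lemma \ref{collapse} and $c=p(b)$. If $\psi\not\leq\gamma$, do the same for $\psi$ and take $c=p(a)$.

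Assume now $\varphi,\psi\leq\gamma$. There is a chain $a=z_0,z_1,\dots,z_k=b$ in which each step lies in $\varphi$ or in $\psi$, and we label each step accordingly. The whole chain is in $K$. Suppose that a step labelled $\psi$ is immediately followed by one labelled $\varphi$, say $z_{i-1}\rel{\psi}z_i\rel{\varphi}z_{i+1}$. Take $p,\mu$ as in proposition \ref{approx} for these three elements. Then
$$p(z_{i-1})=\mu(z_{i-1},z_i,z_i)\;\rel{\varphi}\;\mu(z_{i-1},z_i,z_{i+1})\;\rel{\psi}\;\mu(z_i,z_i,z_{i+1})=p(z_{i+1}).$$
Replace $z_i$ by $\mu(z_{i-1},z_i,z_{i+1})$, and every other $z_j$ by $p(z_j)$. We obtain a chain in $K$ from $p(a)$ to $p(b)$, in which these two labels are exchanged and the others are unchanged.

Repeat this at the critical pair $(p(s),p(t))$, and so on. After finitely many exchanges all the labels $\varphi$ precede all the labels $\psi$. The composite of the polynomials used is the required $p$, and $c$ is the point of the last chain which separates the two groups of labels.
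\end{proof}

\section{The locale of a critical pair}\label{sec:locale}

The polynomials found in section \ref{sec:poly} depend on the finitely many elements under consideration, and applying them produces new elements that must be treated in turn. We now collect all the possible sequences of choices into one locale. We keep \ref{setting} and \ref{abelian}, and fix a critical pair $(s,t)$.

\begin{para}{\bf The tree.}
Let $T$ be the set of finite sequences $\sigma=(p_1,\dots,p_k)$ of unary polynomials of $A$ such that the pair
$$s_\sigma=p_k\cdots p_1(s),\qquad t_\sigma=p_k\cdots p_1(t)$$
is critical. The empty sequence belongs to $T$, and $T$ is closed under initial segments. We write $\sigma p$ for $\sigma$ followed by $p$, so that $\sigma p\in T$ if and only if $p$ is admissible at $(s_\sigma,t_\sigma)$. An \emph{extension} of $\sigma$ is an element of $T$ which has $\sigma$ as an initial segment, possibly $\sigma$ itself.

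Let $K_\sigma$ be the $\gamma$-class of $s_\sigma$. It contains $t_\sigma$, and $p$ maps $K_\sigma$ into $K_{\sigma p}$.
\end{para}

\begin{para}\label{locale}{\bf The locale.}
A subset of $T$ is \emph{open} if it is closed under extensions. For $U$ open, put
$$jU=\{\sigma\in T\mid\text{every extension of $\sigma$ has an extension in }U\}.$$
The open sets with $jU=U$ are the regular open sets. They form a complete Boolean algebra $\Lambda$, in which $0=\emptyset$ and $1=T$ are distinct. The map $j$, from open sets to $\Lambda$, preserves finite meets and takes unions to joins. If every element of an open set $U$ has an extension in an open set $U'$, then $jU\leq jU'$.
\end{para}

\begin{para}\label{sections}{\bf The sections.}
A \emph{section} is a family $x=(x_\sigma)_{\sigma\in D}$, where $D$ is open and $jD=T$, such that $x_\sigma\in K_\sigma$ and $x_{\sigma p}=p(x_\sigma)$ whenever $\sigma\in D$ and $\sigma p\in T$. Let $X$ be the set of sections. It contains $\mathbf{s}=(s_\sigma)$ and $\mathbf{t}=(t_\sigma)$, which are defined on all of $T$.

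Every $a\in K_\sigma$ is the value at $\sigma$ of some section. On the extensions of $\sigma$ its values are determined by $a$. At a sequence $\tau$ incomparable with $\sigma$ we give it the value $s_\tau$. The resulting domain is open, and every element of $T$ has an extension in it.
\end{para}

\begin{definition}\label{Ephi}
For $\varphi\in\Con A$, the $\ell$-relation $E_\varphi\colon X\times X\to\Lambda$ is
$$E_\varphi(x,y)=j\,\{\sigma\in T\mid x_\sigma,y_\sigma\text{ are defined and }x_\sigma\rel{\varphi}y_\sigma\}.$$
\end{definition}

The set in braces is open, because polynomials preserve congruences. We assign values to formulas as in \ref{values}, with $L=\Con A$. We also regard $A$ as an $\mathcal{L}$-structure, reading $R_\varphi$ as $\varphi$. The next lemma transfers statements about $A$ to inequalities in $\Lambda$.

\begin{lemma}\label{transfer}
Let $\alpha(\bar x)$ and $\beta(\bar x,\bar y)$ be finite conjunctions of atomic formulas. Assume that for each $\sigma\in T$, and each tuple $\bar a$ in $K_\sigma$ satisfying $\alpha$ in $A$, there are $p$ with $\sigma p\in T$ and a tuple $\bar b$ in $K_{\sigma p}$ such that $\beta(p(\bar a),\bar b)$ holds in $A$. Then, for every tuple $\bar x$ of sections,
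$$\val{\alpha(\bar x)}\;\leq\;\bigvee_{\bar y}\val{\beta(\bar x,\bar y)},$$
where $\bar y$ ranges over tuples of sections.
\end{lemma}

\begin{proof}
Let $U$ be the open set of those $\sigma$ at which all of $\bar x$ is defined and $\alpha(\bar x_\sigma)$ holds. Since $j$ preserves finite meets and sends the domain of each section to $1$, we have $\val{\alpha(\bar x)}=jU$. Likewise $\val{\beta(\bar x,\bar y)}=jU_{\bar y}$, where $U_{\bar y}$ is defined in the same way from $\beta$.

Let $\sigma\in U$, and take $p$ and $\bar b$ for $\bar a=\bar x_\sigma$. By \ref{sections} there are sections $\bar y$ with $\bar y_{\sigma p}=\bar b$, and then $\sigma p\in U_{\bar y}$. So every element of $U$ has an extension in $\bigcup_{\bar y}U_{\bar y}$, and we conclude by \ref{locale}.
\end{proof}

\begin{theorem}\label{representation}
The $\ell$-relations $E_\varphi$ form a representation of $\Con A$ over $\Lambda$. Moreover $E_\varphi(\mathbf{s},\mathbf{t})=1$ if $(s,t)\in\varphi$, and $E_\psi(\mathbf{s},\mathbf{t})=0$ if $\psi\leq\theta$.
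\end{theorem}

\begin{proof}
R1) is immediate, and R2) holds because $j$ preserves finite meets.

For R3), note that $x_\sigma\rel{\varphi}z_\sigma\rel{\psi}y_\sigma$ implies $(x_\sigma,y_\sigma)\in\varphi\vee\psi$. This gives $E_\varphi\cdot E_\psi\leq E_{\varphi\vee\psi}$. For the opposite inequality, apply lemma \ref{transfer} to the formulas $R_{\varphi\vee\psi}(x,y)$ and $R_\varphi(x,z)\wedge R_\psi(z,y)$. Its hypothesis is proposition \ref{join} at the critical pair $(s_\sigma,t_\sigma)$.

Finally, if $(s,t)\in\varphi$ then $(s_\sigma,t_\sigma)\in\varphi$ for every $\sigma$. If $\psi\leq\theta$ then $(s_\sigma,t_\sigma)\in\psi$ for no $\sigma$.
\end{proof}

The idempotent operations of $A$ need not commute with polynomials, so they do not act on sections. They do act on finitely many values at a time. This is recorded by the sentences $\Loc(\Sigma_\V)$ of \ref{loc}.

\begin{proposition}\label{locvalue}
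Every sentence of $\Loc(\Sigma_\V)$ has value $1$.
\end{proposition}

\begin{proof}
With the notation of \ref{loc}, we apply lemma \ref{transfer} to $\alpha=\bigwedge H$ and $\beta=\bigwedge H^+$. Let $a_1,\dots,a_k\in K_\sigma$ satisfy $H$. Take $p,\mu$ as in proposition \ref{approx}, for the pair $(s_\sigma,t_\sigma)$ and $F=\{a_1,\dots,a_k\}$. Then $\sigma p\in T$ and $K_{\sigma p}=K_\sigma$. Give the variables $w$ the values
$$w_{m,(i_1,i_2,i_3)}=\mu(a_{i_1},a_{i_2},a_{i_3}),\qquad w_{f,(i_1,\dots,i_n)}=f^A\big(p(a_{i_1}),\dots,p(a_{i_n})\big),$$
where $f$ is an idempotent term of $\V$. All these values lie in $K_{\sigma p}$. We check that, together with $x_i=p(a_i)$, they satisfy $H^+$.

The relations in $H^+$ hold because $\mu$, $p$ and $f^A$ preserve congruences. The equations coming from the Mal'cev identities hold by proposition \ref{approx}. The remaining equations are instances of identities of $\V$ at the elements $p(a_i)$.
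\end{proof}

\section{The main theorems}\label{sec:main}

\begin{theorem}\label{main}
Let $\V$ be a congruence modular variety and let $A\in\V$. There are an algebra $B\in\V^\flat$ and an embedding of bounded lattices $\Con A\to\Con B$. In particular, $\Con A$ embeds into the congruence lattice of an algebra with a Mal'cev operation.
\end{theorem}

\begin{proof}
Let $\varphi\not\leq\psi$ in $\Con A$. We first find $C\in\V^\flat$ and a homomorphism of bounded lattices $h\colon\Con A\to\Con C$ with $h(\varphi)\not\leq h(\psi)$.

Choose $(s,t)$ in $\varphi$ but not in $\psi$. By Zorn's lemma there is a congruence $\theta\geq\psi$ which is maximal among those not containing $(s,t)$. Every congruence strictly above $\theta$ contains $(s,t)$. So $\theta$ is completely meet irreducible and $(s,t)$ is critical. Let $\gamma=(\theta:\theta^*)$.

Assume $\theta^*\not\leq\gamma$. Since $A$ has at least two elements, by \ref{flat} there is $C\in\V^\flat$ with at least two elements. Let $h$ be the homomorphism of proposition \ref{nonabelian}, followed by the inclusion of $\{0,1\}$ in $\Con C$. Then $h(\varphi)=1$ and $h(\psi)=0$.

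Assume $\theta^*\leq\gamma$. Consider the representation of theorem \ref{representation}. By that theorem and proposition \ref{locvalue}, the sentence
$$\exists x\,\exists y\;\big(R_\varphi(x,y)\wedge\neg R_\psi(x,y)\big)$$
and all the sentences of $\Loc(\Sigma_\V)$ have value $1$. They therefore hold in the structure $Y$ given by proposition \ref{base}. By proposition \ref{global}, an elementary extension $C$ of $Y$ has operations which satisfy $\Sigma_\V$ and preserve all the relations $R_\chi$. So $C\in\V^\flat$, and each $R_\chi$ is a congruence of $C$. By proposition \ref{base}, $h(\chi)=R_\chi$ defines a homomorphism of bounded lattices. The displayed sentence says that $h(\varphi)\not\leq h(\psi)$.

Now choose such a pair $(C_i,h_i)$ for each instance $i$ of $\varphi\not\leq\psi$. Put $B=\prod_iC_i$, and send $\chi\in\Con A$ to the product congruence $\prod_ih_i(\chi)$. Intersections and composites of product relations are computed coordinatewise, and in $\V^\flat$ the join of two congruences is their composite. So this map is a homomorphism of bounded lattices. It is injective by the choice of the $h_i$.
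\end{proof}

Since the congruences of $B$ permute, we obtain the answer to question (a).

\begin{theorem}
The congruence lattice of every algebra in a congruence modular variety is linear. In particular it satisfies all the higher Arguesian identities. \qed
\end{theorem}

The operations of $\V^\flat$ other than $m$ were included in order to answer question (b).

\begin{theorem}\label{same}
A congruence modular variety $\V$ and the permutable variety $\V^\flat$ have the same congruence variety.
\end{theorem}

\begin{proof}
By theorem \ref{main}, every lattice inequality satisfied by $\V^\flat$ is satisfied by $\V$. Conversely, let $\V$ satisfy $P\leq Q$. By \ref{PW}, it has terms satisfying $U_n(P,Q)$ for some $n$. These terms are idempotent and the identities are linear, so the corresponding operations of $\V^\flat$ satisfy $U_n(P,Q)$ too. Hence $P_2\subseteq Q_n$ holds in $\V^\flat$. Since $\V^\flat$ is permutable, this is $P\leq Q$.
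\end{proof}

The next theorem contains the answer to question (c).

\begin{theorem}
Let $\mathcal{M}$ be the variety of algebras with a single Mal'cev operation. Its congruence variety is the largest modular congruence variety. Moreover, the join of any non-empty family of modular congruence varieties, taken among varieties of lattices, is a modular congruence variety.
\end{theorem}

\begin{proof}
The variety $\mathcal{M}$ is permutable, hence congruence modular. In theorem \ref{main}, $\Con B$ is a sublattice of the congruence lattice of the reduct $(B,m)\in\mathcal{M}$. This proves the first statement.

For the second, by theorem \ref{same} we may assume that the family consists of the congruence varieties of permutable varieties $\W_i$, $i\in I$. Take an $n$-ary operation symbol for each family $(f_i)_{i\in I}$, where $f_i$ is an $n$-ary term of $\W_i$. Each algebra of $\W_i$ becomes an algebra in this signature, with the same congruences, by interpreting such a family as $f_i$. Let $\W$ be the variety generated by all these algebras. A family of Mal'cev terms is a Mal'cev term for $\W$, so $\W$ is permutable.

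An inequality satisfied by $\W$ is satisfied by each $\W_i$. Conversely, if each $\W_i$ satisfies $P\leq Q$, then each has terms satisfying $U_2(P,Q)$. The families of these terms satisfy $U_2(P,Q)$ in $\W$, and so $\W$ satisfies $P\leq Q$. Thus the congruence variety of $\W$ is the required join.
\end{proof}

\begin{para}{\bf Implications between congruence identities.}
For a set $\Gamma$ of lattice inequalities and a lattice inequality $\varepsilon$, write $\Gamma\models_{mod}\varepsilon$ if every congruence modular variety which satisfies $\Gamma$ also satisfies $\varepsilon$.
\end{para}

\begin{theorem}
If $\Gamma\models_{mod}\varepsilon$, then $\Gamma_0\models_{mod}\varepsilon$ for some finite $\Gamma_0\subseteq\Gamma$. For finite $\Gamma$, the set of those $\varepsilon$ with $\Gamma\models_{mod}\varepsilon$ is recursively enumerable.
\end{theorem}

\begin{proof}
Let $\mathcal{M}_\Gamma$ be the variety defined by the Mal'cev identities and by the sets $U_2(P,Q)$, for $P\leq Q$ in $\Gamma$, all written with disjoint operation symbols. We claim that $\Gamma\models_{mod}\varepsilon$ if and only if $\mathcal{M}_\Gamma$ has terms satisfying $U_2(\varepsilon)$.

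The condition is necessary, because $\mathcal{M}_\Gamma$ is permutable and satisfies $\Gamma$. Conversely, assume the condition, and let $\V$ be congruence modular and satisfy $\Gamma$. By theorem \ref{same}, $\V^\flat$ satisfies $\Gamma$. Being permutable, it has terms satisfying the defining identities of $\mathcal{M}_\Gamma$, and hence terms satisfying $U_2(\varepsilon)$. So $\V^\flat$ satisfies $\varepsilon$, and so does $\V$.

The condition in the claim is witnessed by finitely many terms and finitely many equational derivations. Both statements follow.
\end{proof}

\begin{remark}
The embedding in theorem \ref{main} cannot be replaced by an isomorphism. R\r{u}\v{z}i\v{c}ka, T\r{u}ma and Wehrung \cite{RTW} proved that the congruence lattice of the free bounded lattice on $\aleph_2$ generators is not isomorphic to the congruence lattice of any algebra with permuting congruences.
\end{remark}

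By theorem \ref{main}, the lattices which embed into congruence lattices in modular varieties are exactly those which do so in $\mathcal{M}$, and all of them are linear. Our construction starts from a difference term, and it says nothing about a lattice of permuting equivalence relations which is given without any operations. We have not been able to decide the following.

\begin{question}
Does every linear lattice embed into the congruence lattice of an algebra with a Mal'cev operation?
\end{question}

\appendix

\section{Local and global operations}\label{sec:local}

Let $\mathcal{L}$ be a language of binary relation symbols. Let $\Sigma$ be a set of linear identities, in the sense of \ref{flat}, in a set $\Omega$ of operation symbols of positive arity.

\begin{para}\label{loc}{\bf The sentences $\Loc(\Sigma)$.}
Take $k\geq1$, a finite set $\Omega_0\subseteq\Omega$, and a finite set $H$ of formulas $R(x_i,x_j)$, with $R\in\mathcal{L}$ and $1\leq i,j\leq k$. Introduce a variable $w_{f,\bar\imath}$ for each $f\in\Omega_0$, of arity $n$ say, and each $\bar\imath\in\{1,\dots,k\}^n$. Let $H^+$ be the finite set consisting of:
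\begin{enumerate}
\item the formulas $R(w_{f,\bar\imath},w_{f,\bar\jmath})$ such that $R(x_{i_l},x_{j_l})\in H$ for all $l\leq n$;
\item the equations obtained from the identities of $\Sigma$ with symbols in $\Omega_0$, by substituting variables among $x_1,\dots,x_k$ and reading $f(x_{i_1},\dots,x_{i_n})$ as $w_{f,\bar\imath}$.
\end{enumerate}
We denote by $\Loc(\Sigma)$ the set of all the sentences
$$\forall\bar x\;\Big(\bigwedge H\;\to\;\exists\bar w\;\bigwedge H^+\Big).$$
\end{para}

\begin{remark}\label{localops}
Let $Y$ satisfy $\Loc(\Sigma)$, and let $F\subseteq Y$, $\Omega_0\subseteq\Omega$ and $\mathcal{R}\subseteq\mathcal{L}$ be finite. Then there are maps $f'\colon F^n\to Y$, for $f\in\Omega_0$, which preserve the relations in $\mathcal{R}$ and satisfy on $F$ the identities of $\Sigma$ with symbols in $\Omega_0$. To see this, list $F$ without repetitions, and let $H$ consist of all the formulas $R(x_i,x_j)$, with $R\in\mathcal{R}$, which are true of the list. We call these maps \emph{local operations} on $F$.
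\end{remark}

Local operations on different finite sets need not agree. A Mal'cev operation can be used to correct the discrepancy.

\begin{proposition}\label{global}
Assume that $\Sigma$ contains the Mal'cev identities for a symbol $m$. Every $\mathcal{L}$-structure $Y$ satisfying $\Loc(\Sigma)$ has an elementary extension on which there are operations that satisfy $\Sigma$ and preserve all the relations of $\mathcal{L}$.
\end{proposition}

\begin{proof}
We construct an elementary chain $Y=Y_0\preceq Y_1\preceq\cdots$ and, for each $f\in\Omega$ of arity $n$, maps $f_k\colon Y_k^{\,n}\to Y_{k+1}$ such that:
\begin{itemize}
\item[(i)] $f_k$ preserves all the relations;
\item[(ii)] the maps $f_k$ satisfy $\Sigma$ for arguments in $Y_k$;
\item[(iii)] $f_k$ extends $f_{k-1}$, if $k>0$.
\end{itemize}
The union of the chain, with the unions of these maps, is then the required structure. Each $Y_k$ will satisfy $\Loc(\Sigma)$, so remark \ref{localops} applies to it.

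Suppose that $Y_0,\dots,Y_k$ have been constructed, together with the maps $f_l$ for $l<k$. To the elementary diagram of $Y_k$ add a new constant for each value $f_k(\bar u)$, and add the atomic sentences which express (i), (ii) and (iii). A model of this theory provides $Y_{k+1}$ and the maps $f_k$. By compactness, it is enough to interpret the new constants in $Y_k$ so as to satisfy any finitely many of the added sentences. These involve finite sets $\Omega_0\subseteq\Omega$ and $\mathcal{R}\subseteq\mathcal{L}$, and their arguments lie in a finite set $G\subseteq Y_k$. For $k=0$, local operations on $G$ give the interpretation.

Let $k>0$. Since $Y_{k-1}\preceq Y_k$, there is a map $\pi\colon G\to Y_{k-1}$ which fixes $G\cap Y_{k-1}$ pointwise and preserves the relations in $\mathcal{R}$. Take local operations $f'$ on $G\cup\pi(G)$, with values in $Y_k$, for $\Omega_0$ and $\mathcal{R}$. Let $F\subseteq Y_k$ be the finite set consisting of $G\cup\pi(G)$, the values of the maps $f'$, and the elements $f_{k-1}(\pi\bar u)$, for $f\in\Omega_0$ and $\bar u$ in $G$. Take a local Mal'cev operation $M\colon F^3\to Y_k$ preserving $\mathcal{R}$. For $\bar u$ in $G$, define
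$$f''(\bar u)=M\big(f'(\bar u),\;f'(\pi\bar u),\;f_{k-1}(\pi\bar u)\big).$$
We check the three conditions.

Condition (i) holds for the relations in $\mathcal{R}$, since they are preserved by $M$, $f'$, $\pi$ and $f_{k-1}$.

For (ii), consider an identity of $\Sigma$ with symbols in $\Omega_0$, and an assignment of its variables in $G$.\begin{itemize}
\item If the instance is $f(\bar u)=g(\bar v)$, then $f'(\bar u)=g'(\bar v)$, $f'(\pi\bar u)=g'(\pi\bar v)$ and $f_{k-1}(\pi\bar u)=g_{k-1}(\pi\bar v)$. Hence $f''(\bar u)=g''(\bar v)$.
\item If the instance is $f(\bar u)=v$, then the three arguments of $M$ are $v$, $\pi v$ and $\pi v$. Hence $f''(\bar u)=M(v,\pi v,\pi v)=v$.
\end{itemize}

For (iii), let $\bar u$ lie in $G\cap Y_{k-1}$. Then $\pi\bar u=\bar u$, so the first two arguments of $M$ are equal, and $f''(\bar u)=f_{k-1}(\bar u)$.

Thus the values $f''(\bar u)$ give the required interpretation.
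\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} Bourn D., Janelidze Z., \textsl{Approximate Mal'tsev operations}, Theory and Applications of Categories 21 (2008), p. 152--171.

\bibitem{Da} Day A., \textsl{A characterization of modularity for congruence lattices of algebras}, Canadian Mathematical Bulletin 12 (1969), p. 167--173.

\bibitem{DS} Dubuc E.J., Szyld M., \textsl{Tannaka Theory for Topos}, arXiv preprint (October 2015).

\bibitem{Fr} Freese R., \textsl{Finitely based modular congruence varieties are distributive}, Algebra Universalis 32 (1994), p. 104--114.

\bibitem{FHH} Freese R., Herrmann C., Huhn A.P., \textsl{On some identities valid in modular congruence varieties}, Algebra Universalis 12 (1981), p. 322--334.

\bibitem{FJ} Freese R., J\'onsson B., \textsl{Congruence modularity implies the Arguesian identity}, Algebra Universalis 6 (1976), p. 225--228.

\bibitem{FL} Freese R., Lipparini P., \textsl{Finitely based congruence varieties}, Algebra Universalis 85 (2024).

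\bibitem{FM} Freese R., McKenzie R., \textsl{Commutator Theory for Congruence Modular Varieties}, London Mathematical Society Lecture Note Series 125 (1987).

\bibitem{FV} Freese R., Valeriote M., \textsl{On the complexity of some Maltsev conditions}, International Journal of Algebra and Computation 19 (2009), p. 41--77.

\bibitem{H1} Haiman M., \textsl{Proof theory for linear lattices}, Advances in Mathematics 58 (1985), p. 209--242.

\bibitem{H2} Haiman M., \textsl{Arguesian lattices which are not type-1}, Algebra Universalis 28 (1991), p. 128--137.

\bibitem{HM} Hobby D., McKenzie R., \textsl{The Structure of Finite Algebras}, Contemporary Mathematics 76 (1988).

\bibitem{Ho} Horowitz J., \textsl{Computational complexity of various Mal'cev conditions}, International Journal of Algebra and Computation 23 (2013), p. 1521--1531.

\bibitem{J1} J\'onsson B., \textsl{On the representation of lattices}, Mathematica Scandinavica 1 (1953), p. 193--206.

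\bibitem{J2} J\'onsson B., \textsl{Congruence varieties}, Algebra Universalis 10 (1980), p. 355--394.

\bibitem{JT} Joyal A., Tierney M., \textsl{An extension of the Galois theory of Grothendieck}, Memoirs of the American Mathematical Society 51, no. 309 (1984).

\bibitem{Li} Lipparini P., \textsl{Congruence modularity implies the Arguesian law for single algebras with a difference term}, Journal of Algebra 219 (1999), p. 658--681.

\bibitem{Ma} Mal'cev A.I., \textsl{On the general theory of algebraic systems}, Matematicheskii Sbornik 35 (1954), p. 3--20.

\bibitem{Pi} Pixley A.F., \textsl{Local Malcev conditions}, Canadian Mathematical Bulletin 15 (1972), p. 559--568.

\bibitem{RS} Rasiowa H., Sikorski R., \textsl{The Mathematics of Metamathematics}, PWN, Warsaw (1963).

\bibitem{RTW} R\r{u}\v{z}i\v{c}ka P., T\r{u}ma J., Wehrung F., \textsl{Distributive congruence lattices of congruence-permutable algebras}, Journal of Algebra 311 (2007), p. 96--116.

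\bibitem{Wi} Wille R., \textsl{Kongruenzklassengeometrien}, Springer Lecture Notes in Mathematics 113 (1970).

\end{thebibliography}

\end{document}
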